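\documentclass[11pt,letterpaper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{lemma}{section}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Static Bundle Prices Beat One Half\\ in Every Complement-Free Market}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A seller knows the valuations of the buyers in a combinatorial market. She packs her items into disjoint bundles and posts one price for each bundle. The buyers then arrive in an adversarial order, and each buys a most preferred set of the remaining bundles. Half of the optimal welfare is easy to guarantee. Can the seller guarantee more? Eden, Feige and Feldman showed that she can when the buyers are unit-demand with values in $\{0,1\}$, which is the max-min greedy matching problem.

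We show that she can whenever the valuations are subadditive, and in particular whenever they are submodular. There is an absolute constant $\eps>0$ such that every such market has static anonymous bundle prices that guarantee a fraction $\frac12+\eps$ of the optimal welfare, for every arrival order and every way of breaking ties. The prices can be computed from an optimal allocation in polynomial time with value and demand queries. Bundling cannot be avoided in this generality, since item prices are known not to beat $\frac12$ for subadditive buyers.

It follows that every subadditive market has a combinatorial Walrasian equilibrium with a fraction $\frac12+\eps$ of the optimal welfare. For these markets, this improves the bound of $\frac12$ of Feldman, Gravin and Lucier.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

A seller who posts prices gives up control over the allocation. She chooses neither the order in which the buyers come nor what they take, and an early buyer may take goods that a later buyer cannot replace. A basic question is how much welfare must be lost in this way.

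The standard guarantee is one half. Feldman, Gravin and Lucier~\cite{FGL15} obtain half of the optimal welfare with item prices when the valuations are submodular or, more generally, XOS. Their seller needs to know only the distributions of the valuations, and for such a seller one half is the best possible, already with a single item.

A seller who knows the valuations themselves might be expected to do better. Cohen-Addad, Eden, Feldman and Fiat~\cite{CEFF16} asked how much static prices can guarantee to her. Eden, Feige and Feldman~\cite{EFF22} proved a guarantee of more than $0.51$ for unit-demand buyers with values in $\{0,1\}$. In that case the market is a bipartite graph, the prices serve only to rank the items, and the outcome is a greedy matching. Their result cannot extend to all complement-free valuations as long as items are priced separately: Ezra, Feldman, Roughgarden and Suksompong~\cite{EFRS17} showed that item prices do not beat $\frac12$ even for two subadditive buyers and identical items. We therefore allow the seller to package her items before the sale, as in~\cite{FGL16,CEFF16}.

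\vspace{0.1in}
\noindent{\bf Static bundle pricing.}
There is a finite set of items and there are $n$ buyers. Buyer $i$ has a monotone valuation $v_i$ over sets of items, with $v_i(\emptyset)=0$. The valuation is {\em subadditive}, or complement-free, if $v_i(S\cup T)\le v_i(S)+v_i(T)$ for all $S,T$. A {\em menu} is a collection of disjoint bundles of items, which we call {\em lots}, with a price $p_j\ge0$ for each lot $j$. Items that belong to no lot are withheld (equivalently, they get a prohibitive price). For a set $Z$ of lots, $v_i(Z)$ is the value of their union and $p(Z)$ is the sum of their prices.

The menu is the same for all buyers and is never changed. An adversary sees it and orders the buyers. In his turn, buyer $i$ takes a set $Z$ of unsold lots that maximizes $v_i(Z)-p(Z)$, with ties broken by the adversary. The {\em welfare} is the total value of the buyers for what they bought.

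\vspace{0.1in}
\noindent{\bf The bound of one half.}
Offer each bundle of an optimal allocation as a lot, at half of its value to its owner. If the lot is sold, the seller collects this half. If it is not sold, its owner could have bought it, so his utility is at least the other half. Hence the welfare is at least half of the optimum~\cite{FGL16,CEFF16}. This is the analogue of the fact that a maximal matching is at least half as large as a maximum matching. To our knowledge, no better guarantee was known for submodular buyers.

No menu guarantees more than $\frac23$ in general. This follows from an example of~\cite{CEFF16} with three items, in which each pair of items is wanted by one unit-demand buyer with value $1$. Item prices cannot ensure that all three buyers are served, and any other menu has at most two lots.

\subsection{Our Results and Open Problems}

Our main result is that one half can be beaten in every complement-free market.

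\vspace{0.1in}
\noindent{\bf Theorem 1 [main theorem]:}
Let $\eps=10^{-10}$. Every market with subadditive valuations has a menu that guarantees a fraction $\frac12+\eps$ of the optimal welfare, for every arrival order and every way of breaking ties.
\vspace{0.1in}

The constant is tiny and has not been optimized. What matters is that it does not depend on the number of buyers, the number of items, or the range of the values. The proof gives a deterministic polynomial time reduction: from any allocation it computes a menu that guarantees a fraction $\frac12+\eps$ of the welfare of that allocation.

Two features of the unweighted matching problem are missing here. First, a buyer who passes over his own lot may take any number of other lots, whose values may be on very different scales. So there is no graph on which to run the path cover argument of~\cite{EFF22}. Second, the analysis of posted prices usually divides the value of a set among its members, and for subadditive valuations such a division can lose a logarithmic factor.

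We replace the graph by a linear program that measures how well the buyers can be served if nobody may receive his own lot. If they cannot be served well, the dual solution tells the seller which prices she can raise. If they can, the primal solution gives many lots a second potential buyer. We use these second buyers to move prices up and down at no loss in the guarantee. After a random move of this kind, many buyers strictly prefer some other set to their own lot, and this preference is converted into a gain. Values are never divided among lots. Subadditivity is used only to show that every part of a demanded set is worth its price, and that removing a few lots from a set does not destroy much of its value.

The guarantee holds for a class of outcomes that is wider than those of sequential purchases. This gives a second result. A {\em combinatorial Walrasian equilibrium}~\cite{FGL16} is a menu together with an assignment of its lots in which every buyer gets a most preferred set among {\em all} lots, sold or unsold. Feldman, Gravin and Lucier proved that every market has one with half of the optimal welfare.

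\vspace{0.1in}
\noindent{\bf Theorem 2 [equilibrium]:}
Every market with subadditive valuations has a combinatorial Walrasian equilibrium with at least a fraction $\frac12+\eps$ of the optimal welfare.
\vspace{0.1in}

For unit-demand buyers with arbitrary values our menus consist of single items. As a consequence, one half can be beaten for {\em arbitrary} valuations if the seller may limit each buyer to one lot (Section~\ref{sec:unit}).

\vspace{0.1in}
\noindent{\bf Open problems.}
We do not determine the best constant, and we do not improve the constant of~\cite{EFF22} for max-min greedy matching. Nor do we settle whether item prices beat one half for submodular buyers. Perhaps the most interesting question is whether Theorems 1 and 2 hold for valuations with complements.

\subsection{Related Work}

The closest work is~\cite{EFF22}. Our linear program can be viewed as a weighted and fractional version of its spoiling graph, and the idea of gaining from items that have two designated buyers comes from there. Bounding welfare by revenue plus utility is standard~\cite{FGL15,FGL16}. The form in which we use it (Lemma~\ref{lem:cover}) is close to the primal-dual and price-based analyses~\cite{DJK13,EFFS21} of the ranking algorithm of Karp, Vazirani and Vazirani~\cite{KVV90}.

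With known valuations, static prices also beat one half for submodular buyers and identical items, where $\frac23$ can be guaranteed~\cite{EFRS17}. They achieve the optimal welfare for gross substitutes markets with a unique optimum and, with bundling, for superadditive buyers~\cite{CEFF16}. Prices that change between arrivals achieve the optimal welfare for unit-demand buyers~\cite{CEFF16}; see~\cite{BEF20} for further results.

When only distributions are known, subadditive markets are much harder. D\"utting, Kesselheim and Lucier~\cite{DKL20} gave item prices that lose a factor $O(\log\log m)$ with $m$ items, and Correa and Cristi~\cite{CC23} obtained a constant factor with a general online algorithm. Cristi and Zhang~\cite{CZ26} showed that in this setting no online algorithm reaches one half.

For combinatorial Walrasian equilibria, \cite{FGL16} also gives an upper bound of $\frac23$ for general valuations, and shows that without bundling the loss can be linear in the number of items, even for XOS valuations. The variant in which all lots must be sold is studied in~\cite{DFTW14}.

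\section{Proof of Main Result}
\label{sec:main}

For a vector $w$ and a set $Z$ we write $w(Z)=\sum_{j\in Z}w_j$, and for a number $t$ we write $t^+=\max\{t,0\}$. Throughout,
\[
\delta=10^{-4}\qquad\text{and}\qquad \eps=\delta^2/100=10^{-10}.
\]

Given lots with prices $p$ and a set $Y$ of lots, let
\[
U_i(Y)=\max_{Z\subseteq Y}\big(v_i(Z)-p(Z)\big)\ \ge\ 0 .
\]
An {\em outcome} assigns disjoint sets of lots $S_1,\dots,S_n$ to the buyers. It is {\em maximal} if $v_i(S_i)-p(S_i)\ge U_i(Y)$ for every buyer $i$, where $Y$ is the set of unsold lots. Sequential purchases always lead to a maximal outcome, since the lots in $Y$ were available to everyone. The {\em guarantee} of a menu is the smallest welfare of a maximal outcome.

We use two simple tools. In the first, think of $z_{ij}$ as a part of buyer $i$'s utility that he pledges to lot $j$, to be paid if the lot remains unsold.

\begin{lemma}[Pledges]
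\label{lem:cover}
Consider a collection of disjoint lots with real prices $p_j$. Suppose that there are real numbers $z_{ij}$ such that:
\begin{enumerate}
\item $\sum_{j\in Y}z_{ij}\le U_i(Y)$ for every buyer $i$ and every set $Y$ of lots.
\item $\sum_i z_{ij}\ge p_j$ for every lot $j$.
\end{enumerate}
Then the menu that consists of the lots with $p_j\ge0$ has guarantee at least $\sum_jp_j$.
\end{lemma}

\begin{proof}
Let $J$ be the set of lots on the menu, and let $Y\subseteq J$ be the set of unsold lots in a maximal outcome. The welfare is the revenue plus the sum of the utilities. Hence it is at least
\[
p(J\setminus Y)+\sum_iU_i(Y)\ \ge\ p(J\setminus Y)+p(Y)\ =\ p(J)\ \ge\ \sum_jp_j. \qedhere
\]
\end{proof}

For example, arrange an even number of items on a cycle, and let each two consecutive items be wanted by one unit-demand buyer with value $1$. Price the items alternately at $\frac49$ and $\frac23$. Each buyer can pledge $\frac29$ to his cheap item and $\frac13$ to his expensive item. This guarantees $\frac59$ per item, the ratio obtained for Hamiltonian graphs in~\cite{EFF22}.

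The second tool is a well-known property of subadditive valuations (see, e.g.,~\cite{Dob07}).

\begin{lemma}
\label{lem:core}
Let $v$ be subadditive, let $w$ be a price vector, and let $C$ maximize $v(Z)-w(Z)$ over all subsets $Z$ of a set $X$. Then $v(Z)\ge w(Z)$ for every $Z\subseteq C$.
\end{lemma}

\begin{proof}
We have $v(Z)\ge v(C)-v(C\setminus Z)\ge w(Z)$, by subadditivity and by the choice of $C$.
\end{proof}

Fix an allocation $(O_1,\dots,O_n)$ of positive welfare, and let $b_i=v_i(O_i)$. Scale the valuations so that $\sum_ib_i=1$, and let $N=\{i: b_i>0\}$. For $j\in N$ we refer to $O_j$ as {\em lot $j$}, to buyer $j$ as its {\em owner}, and to $b_j$ as its {\em weight}. Thus a subset of $N$ may denote either buyers or their lots. Buyers outside $N$ still take part in the sale. Pledges that we do not specify are zero.

We construct three menus (in Lemmas~\ref{lem:bargain}, \ref{lem:small} and~\ref{lem:gain}), and show that one of them has guarantee at least $\frac12+\eps$.

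\vspace{0.1in}
\noindent{\bf Bargains.}
We first deal with sets of lots whose value to some buyer is much larger than their weight. Start with $I=R=\emptyset$ and go over the buyers $i\in N$ in an arbitrary order. If there is a set $T_i\subseteq N\setminus R$ with
\[
v_i(T_i)\ \ge\ \tfrac52\,b(T_i)+\delta b_i,
\]
choose one such set, add $i$ to $I$, and add the lots of $T_i$ to $R$. We call $T_i$ the {\em bargain} of buyer $i$. At the end, let $L=N\setminus R$ be the remaining lots, and call the buyers in $A=L\setminus I$ {\em active}. Since $R$ only grows,
\begin{equation}
\label{eq:lip}
v_i(Z)\ \le\ \tfrac52\,b(Z)+\delta b_i\qquad\text{for every $i\in A$ and $Z\subseteq L$.}
\end{equation}

\begin{lemma}
\label{lem:bargain}
There is a menu with guarantee at least $\frac12+\frac18b(R)+\frac\delta4b(I)$.
\end{lemma}

\begin{proof}
Offer the lots of $L$, and offer each bargain as a single merged lot. Designate lot $j\in L$ for its owner and $T_i$ for buyer $i$. Every buyer has at most two designated lots, and he pledges to each of them its price, which is set as follows.

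If he has one designated lot, of value $\alpha$ to him, its price is $\frac\alpha2$. If he has two, of values $\alpha\ge\beta$, their prices are $\frac\alpha2-\frac\beta4$ and $\frac\beta2$. The first lot then gives him utility $\frac\alpha2+\frac\beta4$, which covers both pledges, and the second gives him utility $\frac\beta2$, which covers its own pledge. So the conditions of Lemma~\ref{lem:cover} hold.

In each case the lots designated for buyer $i$ have total price at least $\frac12b_i\one[i\in L]+\frac14v_i(T_i)\one[i\in I]$. Hence the guarantee is at least
\[
\tfrac12\big(1-b(R)\big)+\tfrac14\big(\tfrac52b(R)+\delta b(I)\big)\ =\ \tfrac12+\tfrac18b(R)+\tfrac\delta4b(I). \qedhere
\]
\end{proof}

If $b(R)\ge8\eps$ or $b(I)\ge4\eps/\delta=\delta/25$, this menu has guarantee at least $\frac12+\eps$. From now on we assume that neither holds. Then
\begin{equation}
\label{eq:mass}
\tfrac12b(L)\ge\tfrac12-4\eps,\qquad b(A)\ge1-\delta,\qquad b(L\setminus A)\le\delta .
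\end{equation}
The other two menus use only lots of $L$.

\vspace{0.1in}
\noindent{\bf The spoiling program.}
An {\em alternative} for an active buyer $i$ is a set $X\subseteq L\setminus\{i\}$, possibly empty. Let
\[
a_i(X)=v_i(X)-\tfrac12b(X)
\]
be its utility when every lot costs half of its weight. At these prices the buyer's own lot gives him utility $\frac12b_i$. The {\em spoiling program} assigns alternatives to the active buyers fractionally:
\begin{align*}
\Phi=\max\ &\sum_{i\in A}\ \sum_{X\subseteq L\setminus\{i\}}x_{i,X}\,a_i(X)\\
\text{subject to}\quad &\sum_Xx_{i,X}=1\quad(i\in A),\qquad
\sum_{i\in A}\sum_{X\ni j}x_{i,X}\le1\quad(j\in L),\qquad x\ge0 .
\end{align*}
We compare $\Phi$ with $\frac12b(A)$, the utility that the active buyers get from their own lots.

\begin{lemma}
\label{lem:small}
If $\Phi\le\frac12b(A)-\delta$, then there is a menu with guarantee at least $\frac12b(L)+20\eps$.
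\end{lemma}

\begin{proof}
By linear programming duality, there are numbers $y_j\ge0$ for $j\in L$ and $t_i$ for $i\in A$ such that $t(A)+y(L)=\Phi$ and
\[
t_i+y(X)\ge a_i(X)\qquad\text{for every $i\in A$ and every alternative $X$ for $i$.}
\]
The empty alternative gives $t_i\ge0$, so $y(L)\le\Phi\le\frac12$. Define $m_j=(\frac12b_j-t_j+y_j)^+$ for $j\in A$, and $m_j=y_j$ for $j\in L\setminus A$. Then
\begin{equation}
\label{eq:mL}
m(L)\ \ge\ \tfrac12b(A)-t(A)+y(L)\ =\ \tfrac12b(A)-\Phi+2y(L)\ \ge\ \delta+2y(L).
\end{equation}
Let $\kappa=\delta/2$, and offer each lot $j\in L$ at price $p_j=\frac12b_j+\kappa m_j$.

Consider a maximal outcome $(S_i)$ with unsold set $Y$. We claim that
\[
(1-\kappa)m_j\ \le\ y_j+y(S_j)\qquad\text{for every $j\in Y$.}
\]
This is clear if $j\notin A$ or $m_j=0$. Otherwise, note that $S_j$ is an alternative for $j$, because lot $j$ is unsold. Dual feasibility, the inequality $p\ge\frac12b$, and maximality give
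\[
t_j+y(S_j)\ \ge\ a_j(S_j)\ \ge\ v_j(S_j)-p(S_j)\ \ge\ b_j-p_j\ =\ \tfrac12b_j-\kappa m_j .
\]
Adding $y_j-t_j$ to both sides proves the claim.

The sets $\{j\}\cup S_j$ for $j\in Y$ are disjoint, so the claim implies that $(1-\kappa)m(Y)\le y(L)$. Counting the revenue and the utilities of the owners of unsold lots, the welfare is at least
\[
p(L\setminus Y)+\sum_{j\in Y}(b_j-p_j)\ =\ \tfrac12b(L)+\kappa\big(m(L)-2m(Y)\big).
\]
By~\eqref{eq:mL} and $y(L)\le\frac12$, the last term is at least
\[
\kappa\Big(\delta+2y(L)-\frac{2y(L)}{1-\kappa}\Big)\ \ge\ \kappa\Big(\delta-\frac{\kappa}{1-\kappa}\Big)\ \ge\ \frac{\delta^2}5\ =\ 20\eps. \qedhere
\]
\end{proof}

\vspace{0.1in}
\noindent{\bf Moving prices at no loss.}
It remains to handle the case that $\Phi$ is large. Fix an optimal solution $x$ of the spoiling program. For $i\in A$, let $X_i$ be a random alternative that equals $X$ with probability $x_{i,X}$. The symbols $\E$ and $\Pr$ without a subscript refer to these random sets. The {\em load} of lot $j$ is $\ell_j=\sum_{i\in A}\Pr[j\in X_i]\le1$, and the total weight that the solution uses is
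\[
\sigma\ =\ \sum_{j\in L}\ell_jb_j\ =\ \sum_{i\in A}\E\,b(X_i)\ \le\ 1 .
\]

For each value of $X_i$, let $C_i$ be a subset of $X_i$ that maximizes $v_i(Z)-\frac34b(Z)$. By Lemma~\ref{lem:core},
\begin{equation}
\label{eq:core}
v_i(Z)\ge\tfrac34b(Z)\qquad\text{for every $Z\subseteq C_i$.}
\end{equation}
At prices close to $\frac12b$, buyer $i$ therefore profits from whichever part of $C_i$ remains unsold. This allows him to move some of his pledge from his own lot to the lots of $C_i$. The amount that he may move to lot $j$ is
\[
f_{ij}=\frac{b_j}8\cdot\E\Big[\one[j\in C_i]\cdot\min\Big\{1,\frac{b_i}{b(C_i)}\Big\}\Big],
\]
where the expression in the expectation is $0$ if $C_i=\emptyset$. Note that $f_{ii}=0$. Let $F_i=\sum_jf_{ij}$ be the total that may leave lot $i$, with $F_i=0$ for $i\notin A$. Let $H_j=\sum_{i\in A}f_{ij}$ be the total that may enter lot $j$. Then
\begin{equation}
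\label{eq:flows}
F_i=\tfrac18\E\min\{b(C_i),b_i\}\le\tfrac18b_i\quad(i\in A),\qquad\qquad H_j\le\tfrac18\ell_jb_j\le\tfrac18b_j\quad(j\in L).
\end{equation}

Given a set $D\subseteq A$ of buyers who make this move, whom we call {\em donors}, define prices
\[
q_j\ =\ \frac12\Big(b_j+\sum_{i\in D}f_{ij}-\one[j\in D]\,F_j\Big)\qquad(j\in L).
\]
The moved amounts cancel in the sum, so $q(L)=\frac12b(L)$. By~\eqref{eq:flows}, $\frac7{16}b_j\le q_j\le\frac9{16}b_j$. At these prices, the advantage of alternative $X$ over buyer $i$'s own lot is
\[
g_i(X)\ =\ v_i(X)-q(X)-(b_i-q_i).
\]
The quantity that we shall convert into welfare is the total advantage of the buyers who are not donors,
\[
G(D)=\sum_{i\in A\setminus D}\E\,g_i(X_i)^+ .
\]

\begin{lemma}
\label{lem:donors}
If $\Phi\ge\frac12b(A)-\delta$, then there is a set $D\subseteq A$ with $G(D)\ge4\delta$.
\end{lemma}

\begin{proof}
We may assume that $G(\emptyset)=\sum_{i\in A}\E\big(a_i(X_i)-\frac12b_i\big)^+$ is less than $4\delta$. Then
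\begin{equation}
\label{eq:deficit}
\sum_{i\in A}\E\big(\tfrac12b_i-a_i(X_i)\big)^+\ =\ G(\emptyset)+\tfrac12b(A)-\Phi\ \le\ 5\delta .
\end{equation}
By~\eqref{eq:lip} we have $a_i(X)\le2b(X)+\delta b_i$, and hence $\Phi\le2\sigma+\delta$. By~\eqref{eq:mass} we have $\Phi\ge\frac12-\frac32\delta$. It follows that $\sigma\ge0.249$.

We first show that the owners of loaded lots can move a substantial amount. By~\eqref{eq:lip} and the choice of $C_i$,
\[
\tfrac74b(C_i)+\delta b_i\ \ge\ v_i(C_i)-\tfrac34b(C_i)\ \ge\ a_i(X_i)-\tfrac14b(X_i).
\]
So the quantity $\frac47\big(\min\{a_i(X_i),\frac12b_i\}-\frac14b(X_i)-\delta b_i\big)$ is at most $b(C_i)$. It is also at most $b_i$. By~\eqref{eq:flows},
\[
F_i\ \ge\ \tfrac1{14}\Big(\tfrac12b_i-\E\big(\tfrac12b_i-a_i(X_i)\big)^+-\tfrac14\E\,b(X_i)-\delta b_i\Big).
\]
Multiply by $\ell_i$ and sum over $i\in A$. For the positive term, \eqref{eq:mass} gives $\sum_{i\in A}\ell_ib_i\ge\sigma-\delta$. For the negative terms we use $\ell_i\le1$ and~\eqref{eq:deficit}. We get
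\begin{equation}
\label{eq:loadflow}
\sum_{i\in A}\ell_iF_i\ \ge\ \frac1{14}\Big(\frac{\sigma-\delta}2-5\delta-\frac\sigma4-\delta\Big)\ \ge\ 0.004\ =\ 40\delta .
\end{equation}

Now put each active buyer in $D$ independently with probability $\frac12$. Write $d_j=q_j-\frac12b_j$, so that
\[
g_i(X)=a_i(X)-\tfrac12b_i+d_i-d(X).
\]
Condition on the event $i\notin D$. Then $d_i$ has expectation $\frac14H_i$. For $j\ne i$, the expectation of $d_j$ is $\frac14(H_j-f_{ij}-F_j)\le\frac14(H_j-F_j)$. Since $i\notin X_i$, and the event $i\notin D$ has probability $\frac12$,
\[
\E_D\Big[\sum_{i\in A\setminus D}\E\,g_i(X_i)\Big]\ \ge\ \frac12\Big(\Phi-\frac12b(A)+\frac14H(A)-\frac14\sum_{j\in L}\ell_jH_j+\frac14\sum_{j\in A}\ell_jF_j\Big).
\]
The loads are at most $1$, so $H(A)-\sum_j\ell_jH_j\ge-H(L\setminus A)\ge-\delta/8$, by~\eqref{eq:flows} and~\eqref{eq:mass}. With~\eqref{eq:loadflow}, the right hand side is at least $\frac12\big(-\delta-\frac\delta{32}+10\delta\big)\ge4\delta$. Hence some $D$ satisfies $G(D)\ge\sum_{i\in A\setminus D}\E\,g_i(X_i)\ge4\delta$.
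\end{proof}

\vspace{0.1in}
\noindent{\bf From advantage to welfare.}
A buyer who prefers an alternative to his own lot can pledge more than the utility of his own lot. His advantage may disappear when part of the alternative is sold. We therefore spread a small pledge over the alternative, so that each such sale releases him from as much as it costs him.

\begin{lemma}
\label{lem:gain}
If $G(D)\ge4\delta$ for some $D\subseteq A$, then there is a menu with guarantee at least $\frac12b(L)+15\eps$.
\end{lemma}

\begin{proof}
Let $q$ be the prices defined by $D$, let $\bar q=q+\delta b$, and let $\theta=\delta/5$. For $i\in A\setminus D$ and each value of $X_i$, define
\[
r_i=\big(g_i(X_i)-\delta b(X_i)-\delta b_i\big)^+ .
\]
If $r_i>0$, let $K_i$ be a subset of $X_i$ that maximizes $v_i(Z)-\bar q(Z)$. If $r_i=0$, let $K_i=\emptyset$. When $r_i>0$ we have
\begin{equation}
\label{eq:K}
v_i(K_i)-\bar q(K_i)\ \ge\ v_i(X_i)-\bar q(X_i)\ =\ b_i-q_i+r_i+\delta b_i .
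\end{equation}
In particular $r_i\le v_i(K_i)-\delta b_i\le\frac52b(K_i)$, by~\eqref{eq:lip}. Thus $\theta r_i\le\frac\delta2b(K_i)$ in all cases.

For $i\in A\setminus D$ and $j\in L$, let
\[
f'_{ij}=\tfrac\delta2\,b_j\Pr[j\in K_i],\qquad
F'_i=\sum_jf'_{ij}=\tfrac\delta2\,\E\,b(K_i),\qquad
H'_j=\sum_{i\in A\setminus D}f'_{ij}\le\tfrac\delta2\,b_j .
\]
Buyer $i$ will pledge a total of $F'_i$ to other lots, and will reduce the pledge to his own lot by
\[
c_i=(1+\theta)F'_i-\theta\,\E\,r_i .
\]
Since $0\le\theta\,\E\,r_i\le F'_i$, we have $0\le c_i\le2F'_i$. Let $c_j=0$ for all other $j\in L$. The final prices are
\[
p_j=q_j+\tfrac12(H'_j-c_j)\qquad(j\in L).
\]
They satisfy
\begin{equation}
\label{eq:p}
p_j\le q_j+\tfrac\delta4b_j\quad(j\in L),\qquad\qquad p_i\ge q_i-F'_i\quad(i\in A\setminus D).
\end{equation}
Some of them may be negative, which Lemma~\ref{lem:cover} permits. The pledges are as follows, where $j\ne i$:
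\[
\begin{array}{lll}
i\in D: & z_{ii}=b_i-p_i-F_i,\qquad & z_{ij}=f_{ij};\\[2pt]
i\in A\setminus D:\qquad & z_{ii}=b_i-p_i-c_i, & z_{ij}=f'_{ij};\\[2pt]
i\in L\setminus A: & z_{ii}=b_i-p_i, & z_{ij}=0 .
\end{array}
\]
By the definitions of $q$ and $p$, the total pledge to lot $j$ is $2q_j+H'_j-c_j-p_j=p_j$. This is the second condition of Lemma~\ref{lem:cover}. For the first condition, fix $Y\subseteq L$. The condition is clear for buyers who are not active, and there are four other cases.

\begin{enumerate}

\item {\em $i\in D$ and $i\in Y$.} His pledges to $Y$ sum to at most $z_{ii}+F_i=b_i-p_i\le U_i(Y)$.

\item {\em $i\in D$ and $i\notin Y$.} His pledges to $Y$ sum to at most $\frac18\E\,b(C_i\cap Y)$. By~\eqref{eq:p}, $p_j\le\frac58b_j$ for every $j$. By~\eqref{eq:core}, for each value of $X_i$,
\[
U_i(Y)\ \ge\ v_i(C_i\cap Y)-p(C_i\cap Y)\ \ge\ \tfrac18b(C_i\cap Y).
\]

\item {\em $i\in A\setminus D$ and $i\notin Y$.} His pledges to $Y$ sum to $\frac\delta2\E\,b(K_i\cap Y)$. By Lemma~\ref{lem:core} and~\eqref{eq:p}, for each value of $X_i$,
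\[
U_i(Y)\ \ge\ \bar q(K_i\cap Y)-p(K_i\cap Y)\ \ge\ \tfrac\delta2b(K_i\cap Y).
\]

\item {\em $i\in A\setminus D$ and $i\in Y$.} His pledges to $Y$ sum to $b_i-p_i-c_i+\frac\delta2\E\,b(K_i\cap Y)$, which is the expectation of
\begin{equation}
\label{eq:target}
b_i-p_i-\theta F'_i+\theta r_i-\tfrac\delta2b(K_i\setminus Y).
\end{equation}
We show that $U_i(Y)$ is at least~\eqref{eq:target} for each value of $X_i$. His own lot gives $U_i(Y)\ge b_i-p_i$, which suffices if $r_i=0$. Suppose that $r_i>0$. Using subadditivity and $p(K_i\cap Y)\le\bar q(K_i)$, then \eqref{eq:K} and~\eqref{eq:lip}, and then~\eqref{eq:p}, we also have
\begin{align*}
U_i(Y)\ &\ge\ v_i(K_i\cap Y)-p(K_i\cap Y)\\
&\ge\ v_i(K_i)-\bar q(K_i)-v_i(K_i\setminus Y)\\
&\ge\ b_i-q_i+r_i-\tfrac52b(K_i\setminus Y)\\
&\ge\ b_i-p_i-F'_i+r_i-\tfrac52b(K_i\setminus Y).
\end{align*}
Take $\theta$ times this bound plus $1-\theta$ times the bound $b_i-p_i$. Since $\frac52\theta=\frac\delta2$, the result is~\eqref{eq:target}.

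\end{enumerate}

Lemma~\ref{lem:cover} now gives a menu with guarantee at least $p(L)$. With sums over $i\in A\setminus D$, we have $H'(L)=\sum_iF'_i\le\frac\delta2$ and $\sum_i\E\,r_i\ge G(D)-\delta\sigma-\delta\ge2\delta$. Therefore
\[
p(L)\ =\ q(L)+\frac\theta2\sum_i\big(\E\,r_i-F'_i\big)\ \ge\ \frac12b(L)+\frac\delta{10}\cdot\frac{3\delta}2\ =\ \frac12b(L)+15\eps . \qedhere
\]
\end{proof}

We can now prove the main theorem. For its algorithmic part we assume, as in~\cite{FGL16}, access to the buyers in the market whose goods are the bundles $O_j$. A {\em value query} returns $v_i(Z)$ for a set $Z$ of these bundles, and a {\em demand query} returns a set $Z$ that maximizes $v_i(Z)-w(Z)$ for given prices $w$. Running time is measured in terms of the size of the market and the bit length of the values, which are then assumed to be rational.

\begin{thm}
\label{thm:main}
Let the valuations be subadditive, and let $(O_1,\dots,O_n)$ be any allocation. There is a menu under which every maximal outcome has welfare at least $(\frac12+\eps)\sum_iv_i(O_i)$, where $\eps=10^{-10}$. In particular, this bound holds for every arrival order and every way of breaking ties. Given the allocation, the menu can be computed deterministically in polynomial time with value and demand queries.
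\end{thm}

\begin{proof}
If the allocation has zero welfare there is nothing to prove, so scale its welfare to $1$. If $b(R)\ge8\eps$ or $b(I)\ge\delta/25$, use the menu of Lemma~\ref{lem:bargain}. Otherwise~\eqref{eq:mass} holds. If $\Phi\le\frac12b(A)-\delta$, use the menu of Lemma~\ref{lem:small}. If not, take the set $D$ of Lemma~\ref{lem:donors} and use the menu of Lemma~\ref{lem:gain}. In the last two cases the guarantee is at least $\frac12b(L)+15\eps\ge\frac12+11\eps$.

We turn to the running time. A demand query can be restricted to a subset of the lots by giving prohibitive prices to the others. One such query, at prices $\frac52b$, finds a bargain for a buyer if he has one. Demand queries at prices $\frac12b+y$ separate the dual of the spoiling program. As usual for configuration programs~\cite{NS06}, the ellipsoid method then finds an optimal dual solution and an optimal primal solution of polynomial support. Each of the sets $C_i$ and $K_i$ takes one query for each alternative in the support, and all expectations over the $X_i$ are explicit sums. Finally, $\sum_{i\in A\setminus D}\E\,g_i(X_i)$ is an explicit polynomial of degree two in the indicator variables of $D$. If $D=\emptyset$ does not satisfy Lemma~\ref{lem:donors}, the method of conditional expectations finds a set that does.
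\end{proof}

\section{Unit-Demand Buyers}
\label{sec:unit}

A buyer is {\em unit-demand} if his value for a set is the largest of his values for its items. Such buyers need no bundling.

\begin{corollary}
\label{cor:unit}
For unit-demand buyers with arbitrary nonnegative values, static item prices guarantee a fraction $\frac12+\eps$ of the optimal welfare.
\end{corollary}

\begin{proof}
Take an optimal allocation in which every buyer gets at most one item. Lots are merged only in Lemma~\ref{lem:bargain}. If a set is a bargain for a unit-demand buyer, then so is his favorite item in it. Hence all bargains can be chosen to be single items.
\end{proof}

\begin{corollary}
For arbitrary monotone valuations, if each buyer may purchase at most one lot, then there is a menu that guarantees a fraction $\frac12+\eps$ of the optimal welfare for every arrival order.
\end{corollary}

\begin{proof}
Regard the bundles of an optimal allocation as items. Under the purchase limit the buyers are unit-demand over these items, and the optimal welfare is unchanged. Apply Corollary~\ref{cor:unit}.
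\end{proof}

\section{Combinatorial Walrasian Equilibrium}
\label{sec:cwe}

Recall that a combinatorial Walrasian equilibrium is a menu together with an outcome in which each buyer's set maximizes his utility over all sets of lots. Lots may remain unsold. Feldman, Gravin and Lucier~\cite{FGL16} reach an equilibrium from the half-price menu by merging lots and raising prices. The next lemma applies their idea to an arbitrary menu. We include a short proof.

\begin{lemma}
\label{lem:cwe}
For every menu there is a combinatorial Walrasian equilibrium whose welfare is at least the guarantee of the menu.
\end{lemma}

\begin{proof}
Let $p$ be the prices of the menu. A {\em state} is an outcome $(S_i)$ together with a payment $\pi_i\ge p(S_i)$ for every {\em served} buyer, that is, every buyer with $S_i\ne\emptyset$. The {\em goods} of the state are the nonempty sets $S_i$, each regarded as one indivisible good of price $\pi_i$, and the unsold lots at their original prices. A buyer {\em demands} a set of goods if it maximizes his utility over all sets of goods. The state is {\em stable} if every served buyer demands the good that he holds.

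The state with no served buyer is stable. For each outcome, the payments that make it stable form a compact set. So we may choose a stable state that maximizes the total price of the goods, subject to this minimizes the number of goods, and subject to this maximizes the total utility of the buyers.

Suppose that an unserved buyer $i_0$ gets positive utility from some set of goods. Draw an arc from buyer $i$ to buyer $k$ if $i$ demands the single good held by $k$. Let $Q$ be the set of buyers reachable from $i_0$, including $i_0$. There are two cases.

\begin{enumerate}

\item {\em Every set demanded by a buyer in $Q$ is a single good held by some buyer.} The holders of these goods are exactly the buyers in $Q\setminus\{i_0\}$, and there is at least one. Raise the prices of all their goods by the same small amount. For each of these buyers, all demanded sets lose the same utility, and all other sets were strictly worse. For the other served buyers, the price of their own good is unchanged. The state remains stable and the total price increases, a contradiction.

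\item {\em Some $k\in Q$ demands a set $Z$ that is not a single held good.} Let $i_0,i_1,\dots,i_t=k$ be a simple path. Give $Z$ to $k$ as one good, at the sum of its prices (if $Z$ is empty, $k$ becomes unserved). For $s<t$, give $i_s$ the former good of $i_{s+1}$, unless this good is in $Z$, in which case $i_s$ is unserved. Buyers off the path whose goods are in $Z$ become unserved. Every served buyer now holds a set that he demanded before, and no new choices were created. So the state is stable, and the total price is unchanged. If $|Z|\ge2$, the number of goods decreases. Otherwise $Z$ is empty or is one unsold lot. Then the number of goods is unchanged, the utility of $i_0$ increases, and all other utilities stay the same. Either way we have a contradiction.

\end{enumerate}

Hence every unserved buyer demands the empty set, and the state is an equilibrium. The unsold lots have their original prices and $\pi_i\ge p(S_i)$ for every served buyer. Therefore $(S_i)$ is a maximal outcome of the original menu, and its welfare is at least the guarantee.
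\end{proof}

\begin{thm}
\label{thm:cwe}
Every market with subadditive valuations has a combinatorial Walrasian equilibrium with at least a fraction $\frac12+\eps$ of the optimal welfare.
\end{thm}

\begin{proof}
Apply Theorem~\ref{thm:main} to an optimal allocation, and apply Lemma~\ref{lem:cwe} to the resulting menu.
\end{proof}

\end{document}
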